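\documentclass[12pt,leqno]{article}
\usepackage{amssymb,amsmath,amsthm,a4}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}
\newcommand{\cI}{\mathcal I}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cV}{\mathcal V}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\Om}{\Omega}
\newcommand{\Ga}{\Gamma}
\newcommand{\De}{\Delta}
\newcommand{\la}{\lambda}
\newcommand{\si}{\sigma}
\newcommand{\eps}{\varepsilon}
\newcommand{\pa}{\partial}
\newcommand{\ov}{\overline}
\newcommand{\id}{\mathrm{id}}
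\newcommand{\supp}{\operatorname{supp}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\step}[2]{\medskip\noindent{\sc Step #1:} #2\\}

\begin{document}

\title{The Morse--Smale property for semilinear heat equations on generic domains}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $f:\R\to\R$ be real analytic, or of class $\cC^\infty$ with $f''(0)\ne0$, and consider the equation
\[
  u_t=\De u+f(u)
\]
with Dirichlet boundary conditions on a bounded domain $\Om\subset\R^n$, $n\ge2$. Keeping $f$ fixed, we show that for a generic domain of class $\cC^m$, $3\le m\le\infty$, all equilibria are hyperbolic and their stable and unstable manifolds intersect transversally. It suffices to deform an arbitrarily small piece of the boundary. The result covers the Allen--Cahn, Fisher and Gelfand equations. It also holds for a residual set of nonlinearities $f\in\cC^2(\R)$.
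\end{abstract}

\section{Introduction and main results}

We study the connecting orbits of the semilinear heat equation
\begin{equation}\label{eq:main}
  u_t=\De u+f(u)\quad\text{in }\Om,\qquad u=0\quad\text{on }\pa\Om,
\end{equation}
where $\Om\subset\R^n$ is a bounded connected open set and $f\in\cC^2(\R)$. This equation generates a local gradient semiflow on $W^{1,p}_0(\Om)$, $p>n$. An equilibrium $e$ is \emph{hyperbolic} if $0$ is not a Dirichlet eigenvalue of $\De+f'(e)$. As in \cite{BP}, we say that \eqref{eq:main} has the \emph{Morse--Smale property} if all equilibria are hyperbolic and, for any two equilibria $e_\pm$, the unstable manifold of $e_-$ and the stable manifold of $e_+$ intersect transversally. The question treated here is whether, for a given $f$, this holds on a generic domain.

The Morse--Smale property makes the global dynamics robust. It forces the Morse index to drop along every connecting orbit. If in addition $uf(u)<0$ for large $|u|$, as for the Allen--Cahn equation
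\[
  u_t=\De u+\la(u-u^3),\qquad \la>0,
\]
then the flow on the global attractor is structurally stable \cite{HMO}. For $n=1$ transversality is automatic, by theorems of Henry \cite{He85} and Angenent \cite{An}. For $n\ge2$ it can fail \cite{Po94}. Brunovsk\'y and Pol\'a\v cik \cite{BP} proved that it holds for a generic nonlinearity $f(x,u)$. The dependence on $x$ is essential there: Pol\'a\v cik \cite{Po99} showed that on a fixed domain transversality need not be generic among the homogeneous nonlinearities $f(u)$. If the form of \eqref{eq:main} is to be kept, one therefore has to vary the domain. Generic hyperbolicity of equilibria with respect to the domain is classical \cite{ST,He05}. To our knowledge, generic transversality has remained open, even for the Allen--Cahn equation and even if $f(u)$ and $\Om$ are varied together.

To state the results, let $n\ge2$, let $\Om\subset\R^n$ be a bounded domain of class $\cC^\infty$, and let $O\subset\R^n$ be an open set with
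\[
  \Ga:=O\cap\pa\Om\ne\emptyset .
\]
For instance, $O$ may be $\R^n$ or a small ball. For $3\le m\le\infty$ let $Y^m$ be the closure in $\cC^m(\ov\Om,\R^n)$ of the smooth vector fields with support in $O$. Choose $\delta>0$ so small that $\id+\phi$ embeds $\ov\Om$ into $\R^n$ whenever $\|\phi\|_{\cC^1}<\delta$, and put
\[
  \cB^m:=\{\phi\in Y^m:\|\phi\|_{\cC^1}<\delta\},\qquad \Om_\phi:=(\id+\phi)(\Om).
\]

\begin{thm}\label{thm:main}
Suppose that $f\in\cC^\infty(\R)$ is real analytic or satisfies $f''(0)\ne0$. Then for $3\le m\le\infty$ the set
\[
  \cM^m(f):=\{\phi\in\cB^m:\text{\eqref{eq:main} has the Morse--Smale property on }\Om_\phi\}
\]
is a dense $G_\delta$ in $\cB^m$.
\end{thm}

\begin{rem}\rm
a) No growth or sign condition is imposed, and $f(0)$ need not vanish. The theorem applies to every polynomial, in particular to the Allen--Cahn and Fisher nonlinearities, and to $f(u)=\la e^u$.

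b) The result of \cite{BP} has been extended to nonlinearities $f(x,u,\nabla u)$ in \cite{JR,BJR} and to damped wave equations in \cite{BR}. In these papers the perturbation depends on $x$ and on the value of the solution, so it can be used to single out a place and a time on a given orbit. A deformation of the domain is a function on $\pa\Om$ alone and acts at all times.

c) We start from the argument by which Bartsch, Micheletti and Pistoia \cite{BMP} proved that functions of Kirchhoff--Routh type are Morse on generic domains. There Hadamard's formula identifies the obstruction to transversality as the vanishing of a product of two normal derivatives, and unique continuation shows that neither factor vanishes. For a connecting orbit $u$ and a solution $\psi$ of the adjoint equation, the obstruction is only the vanishing of a time integral,
\begin{equation}\label{eq:obstruction}
  \int_\R\pa_\nu u(x,t)\,\pa_\nu\psi(x,t)\,dt=0\qquad\text{for }x\in\Ga .
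\end{equation}
We show that if \eqref{eq:obstruction} persists under deformations, then so do the identities with $\pa_\nu u$ replaced by any of its time derivatives. For analytic $f$, the Fourier transform in $t$ then restores the product structure. If $f''(0)\ne0$ we obtain nonlinear identities as well, and these allow us to localize in time.

d) Differentiating a persistent degeneracy along rapidly oscillating deformations is an idea of Henry \cite{He05}, who used it for stationary problems. The expansion in Proposition~\ref{prop:osc} is a variant of the computation of the symbol of the Dirichlet-to-Neumann map; cf.\ \cite{LU}. What is new is that this procedure can be iterated indefinitely, and that it recovers the time variable.
\end{rem}

Theorem~\ref{thm:main} also yields a spatially homogeneous counterpart of the theorem of Brunovsk\'y and Pol\'a\v cik. In the next statement $\cC^r(\R)$ carries either the Whitney topology or the topology of locally uniform convergence of the derivatives.

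\begin{thm}\label{thm:generic}
Let $2\le r\le\infty$ and $3\le m\le\infty$. For every $f$ in a residual subset of $\cC^r(\R)$ the set $\cM^m(f)$ is a dense $G_\delta$ in $\cB^m$.
\end{thm}

We do not know whether Theorem~\ref{thm:main} holds for every smooth $f$: a prescribed non-analytic $f$ with $f''(0)=0$ is not covered. Nor do we treat Neumann boundary conditions. Our proof uses the fact that $f'(u)$ is independent of time on the boundary.

\section{Connecting orbits under domain variations}

A \emph{connecting orbit} is a bounded non-stationary solution $u$ of \eqref{eq:main} on $\Om\times\R$ that converges uniformly to hyperbolic equilibria $e_\pm$ as $t\to\pm\infty$. Its adjoint equation is
\begin{equation}\label{eq:adj}
  -\psi_t=\De\psi+f'(u)\psi\quad\text{in }\Om\times\R,\qquad\psi=0\quad\text{on }\pa\Om\times\R .
\end{equation}
Fix $\alpha\in(0,1)$. For an integer $k\ge0$ and $\eps\ge0$, let $\cH^k_\eps$ be the Banach space of all $w$ such that $\cosh(\eps t)w$ has finite norm in the parabolic H\"older space $\cC^{k+\alpha,(k+\alpha)/2}(\ov\Om\times\R)$. Let $\cD^k_\eps$ be the subspace of $\cH^{k+2}_\eps$ of functions vanishing on $\pa\Om\times\R$.

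We use the following known facts. The first holds for $f\in\cC^2$ and domains of class $\cC^3$. In the others, and in the rest of this section, $f$ and $\Om$ are of class $\cC^\infty$. Then all derivatives of a connecting orbit are bounded, by Schauder estimates.

\begin{itemize}
\item[(F1)] For a connecting orbit, $u-e_\pm$ and $u_t$ tend to $0$ uniformly and exponentially as $t\to\pm\infty$. The unstable manifold of $e_-$ and the stable manifold of $e_+$ are transversal along $u$ if and only if \eqref{eq:adj} has no bounded solution $\psi\ne0$. See \cite[Section 4]{BP} and \cite[Appendix B]{JR}.

\item[(F2)] Let $q\in\bigcap_k\cH^k_0$ converge uniformly to $q_\pm(x)$ as $t\to\pm\infty$, and let $\De+q_\pm$ be invertible. Then $\pa_t-\De-q:\cD^k_0\to\cH^k_0$ is a Fredholm operator. The bounded solutions of $-\psi_t=\De\psi+q\psi$, $\psi|_{\pa\Om}=0$, form a finite-dimensional space and decay exponentially. The range consists of those $h$ with $\iint h\psi=0$ for all such $\psi$. This is the Fredholm alternative for equations with exponential dichotomies on both half-lines \cite{Pa,Zh,BP}, combined with Schauder estimates.

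\item[(F3)] If $f$ is analytic, the solution, with values in a fractional power space embedded in $\cC^1(\ov\Om)$, is an analytic function of $t>0$ and of the initial value \cite[Corollary 3.4.6]{He81}. A connecting orbit is relatively compact, so there is a $C$ with $\|\pa_t^ju(\cdot,t)\|_{\cC^1}\le C^{j+1}j!$ for all $j$ and $t$.

\item[(F4)] Unique continuation: if $\De w+cw=0$ in $\Om$ with $c$ bounded, and $w=\pa_\nu w=0$ on a non-empty open subset of $\pa\Om$, then $w=0$.
\end{itemize}

The next lemma is also standard (cf.\ \cite{He85,JR}); we include the argument.

\begin{lem}\label{lem:asy}
Let $u$ be a connecting orbit, and let $w$ be either $u_t$ or a bounded solution $\psi\ne0$ of \eqref{eq:adj}. Then there are $\mu_\pm>0$ and Dirichlet eigenfunctions $w_\pm\ne0$ of $\De+f'(e_\pm)$ such that for all $j\ge0$
\[
  e^{\mu_\pm|t|}\pa_t^jw(\cdot,t)\to(\mp\mu_\pm)^jw_\pm\quad\text{in }\cC^\infty(\ov\Om)\text{ as }t\to\pm\infty .
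\]
\end{lem}

\begin{proof}
After reversing time if necessary, we have $w_t+A_\pm w=r_\pm w$. Here $A_\pm$ are invertible Schr\"odinger operators, and $r_\pm$ and its derivatives are $O(e^{-\eta|t|})$ as $t\to\pm\infty$, for some $\eta>0$. We use $L^2$ norms. As long as $w\ne0$, the quotient $N=\langle A_+w,w\rangle/\|w\|^2$ is bounded below and satisfies
\[
  N'=\frac{2\langle(A_+-N)w,r_+w\rangle-2\|(A_+-N)w\|^2}{\|w\|^2}\le\tfrac12\|r_+\|_\infty^2,
  \qquad(\log\|w\|)'=-N+O(1).
\]
Hence $\|w(t)\|\ge ce^{-C|t|}$ on $\R$ with $c>0$. At either end, the supremum $\mu$ of all $s$ with $\|w\|=O(e^{-s|t|})$ therefore lies in $[0,\infty)$. Since $r_\pm w=O(e^{-(\mu+\eta/2)|t|})$, variation of constants gives
\[
  w=e^{-\mu|t|}w_\pm+O(e^{-(\mu+\eta')|t|}),\qquad A_\pm w_\pm=\pm\mu w_\pm,
\]
for some $\eta'>0$. The definition of $\mu$ forces $w_\pm\ne0$, and then $\mu>0$ because $A_\pm$ is invertible. Schauder estimates for the remainder finish the proof.
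\end{proof}

We now let the domain vary. Functions on $\Om_\phi$ are pulled back to $\Om$ by $\id+\phi$, and $\De_\phi$ denotes the pulled back Laplacian. Put
\[
  U=(u,\psi),\qquad J=\mathrm{diag}(1,-1),\qquad \mathbf f(U)=(f(u),f'(u)\psi).
\]
For $\eps>0$ set $X^k=\cD^k_0\times\cD^k_\eps$ and $Z^k=\cH^k_0\times\cH^k_\eps$. The maps
\[
\begin{aligned}
  \cG&:\cD^k_0\times\cB^{k+3}\to\cH^k_0, &\qquad \cG(u,\phi)&=u_t-\De_\phi u-f(u),\\
  \cF&:X^k\times\cB^{k+3}\to Z^k, &\qquad \cF(U,\phi)&=JU_t-\De_\phi U-\mathbf f(U)
\end{aligned}
\]
are smooth, since the coefficients of $\De_\phi$ are rational functions of $D\phi$ and $D^2\phi$. We write
\[
  v=v(U,\phi)=(a,b)
\]
for the derivative of $U=(u,\psi)$ along the \emph{inner} unit normal of $\Om_\phi$, regarded as a function on $\pa\Om\times\R$. It depends smoothly on $(U,\phi)$, with values in the corresponding weighted H\"older spaces of order $k+1+\alpha$.

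It is enough to compute derivatives at $\phi=0$. At any other $\phi\in\cB^\infty$ one takes $\Om_\phi$ as the reference domain, and a vector field $V$ on $\Om_\phi$ corresponds to the direction $V\circ(\id+\phi)$. We shall do this without further mention. Let $\nu$ be the inner unit normal, $\rho$ the distance to $\pa\Om$, and $\beta=\De\rho$ near $\pa\Om$. Put
\[
  \cL=J\pa_t-\De-\mathbf q,\qquad
  \mathbf q=D\mathbf f(U)=\begin{pmatrix}f'(u)&0\\ f''(u)\psi&f'(u)\end{pmatrix}.
\]
Hadamard's formula takes the following form.

\begin{prop}\label{prop:had}
Let $U\in\bigcap_kX^k$ satisfy $\cF(U,0)=0$, and let $V\in Y^\infty$ with $V=\si\nu$ on $\pa\Om$. If $W\in Z^{k+2}$ and $W=-\si v$ on $\pa\Om\times\R$, then $\dot U:=W+V\cdot\nabla U$ lies in $X^k$ and
\begin{align}
  D\cF(U,0)[\dot U,V]&=\cL W,\label{eq:DF}\\
  Dv(U,0)[\dot U,V]&=\pa_\nu W-\si\big(\beta v+\mathbf f(0)\big).\label{eq:Dv}
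\end{align}
Moreover, for every $\dot u\in\cD^0_0$,
\begin{equation}\label{eq:had}
  \int_\R\int_\Om\psi\,D\cG(u,0)[\dot u,V]\,dx\,dt=\int_{\pa\Om}\si(x)\int_\R a(x,t)\,b(x,t)\,dt\,dS_x .
\end{equation}
\end{prop}

\begin{proof}
The chain rule gives $\frac{d}{ds}\big|_{s=0}\De_{sV}U=V\cdot\nabla\De U-\De(V\cdot\nabla U)$. Since $JU_t=\De U+\mathbf f(U)$, this equals $\cL(V\cdot\nabla U)$, and \eqref{eq:DF} follows.

The variation of the unit normal is tangential, while $\nabla U$ is normal on $\pa\Om$. Hence $Dv[\dot U,V]=\pa_\nu W+\si\pa_\rho^2U$. On the boundary the equation reads $\pa_\rho^2U+\beta v+\mathbf f(0)=0$, which gives \eqref{eq:Dv}.

Finally, $D\cG[\dot u,V]=w_t-\De w-f'(u)w$ with $w=\dot u-V\cdot\nabla u$, and $w=-\si a$ on the boundary. Green's formula and \eqref{eq:adj} give \eqref{eq:had}.
\end{proof}

Next we let $\si$ oscillate. All derivatives are extended complex linearly to complex variations. Let $\theta$ be a smooth real function on an open set $\Ga'\subset\Ga$ with $|\nabla\theta|=1$. Near any point of $\Ga$ there is such a function with prescribed unit gradient at that point, namely the signed distance within $\pa\Om$ to a suitable hypersurface. Put
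\[
  \pa_\theta=\nabla\theta\cdot\nabla,\qquad\De_\perp=\De_{\pa\Om}-\pa_\theta^2 .
\]
The symbol $E_j$ stands for a scalar differential operator of order at most $j$ on $\Ga'$, with smooth complex coefficients \emph{independent of $t$}. It may change from one occurrence to the next.

\begin{prop}\label{prop:osc}
Let $U$ be as in Proposition~\ref{prop:had}, let $k\ge0$ and $M=k+5$. There are smooth functions $v_0,\dots,v_M$ on $\Ga'\times\R$ with the following property. For every $\chi\in\cC_c^\infty(\Ga')$ and $\la\ge1$ there is a variation $(\dot U_\la,V_\la)$ in the complexification of $X^k\times Y^\infty$, with $V_\la=\chi e^{i\la\theta}\nu$ on $\pa\Om$, such that
\begin{equation}\label{eq:res}
  \|D\cF(U,0)[\dot U_\la,V_\la]\|_{Z^k}=O(\la^{-3})\qquad\text{as }\la\to\infty .
\end{equation}
The function $\dot v=Dv(U,0)[\dot U_\la,V_\la]$ vanishes outside $\supp\chi$, and in the interior of $\{\chi=1\}$
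\begin{equation}\label{eq:exp}
  \dot v=e^{i\la\theta}\Big(\la v+\sum_{j=0}^M\la^{-j}v_j\Big).
\end{equation}
The first coefficients are
\begin{align}
  v_0&=-i\pa_\theta v-\mathbf f(0)+E_0v,\label{eq:v0}\\
  v_1&=\tfrac12(Jv_t-\De_\perp v)+E_1v,\label{eq:v1}\\
  v_2&=-\tfrac14f''(0)\,(a^2,2ab)+\tfrac i2\pa_\theta(Jv_t-\De_\perp v)+E_0Jv_t+E_2v.\label{eq:v2}
\end{align}
If $n=2$, then $\De_\perp=0$ and $E_2$ may be replaced by $E_1$ in \eqref{eq:v2}.
\end{prop}

\begin{proof}
We use boundary normal coordinates $(y,\rho)$, $y\in\Ga'$. Then $\De=\pa_\rho^2+\beta\pa_\rho+\De'$, where a prime marks an operator on the level sets of $\rho$.

\step{1}{Construction of the variations.}
The equation $\nabla S\cdot\nabla S=0$, with $S=i\theta$ and $S_\rho=-1$ at $\rho=0$, determines a formal power series in $\rho$. Let $S$ be a smooth function with this Taylor series. Over $\supp\chi$ we have $\operatorname{Re}S\le-\rho/2$ for small $\rho$. With $T=2\nabla S\cdot\nabla+\De S$,
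\begin{equation}\label{eq:conj}
  \cL(e^{\la S}A)=e^{\la S}\big(\cL A-\la TA-\la^2(\nabla S\cdot\nabla S)A\big).
\end{equation}
Set $A_{-1}=0$ and consider the transport equations $TA_j=\cL A_{j-1}$, $0\le j\le M$. They can be written as
\begin{equation}\label{eq:transport}
  \pa_\rho A_j=\cV A_j+\gamma\cL A_{j-1},\qquad
  \gamma=\frac1{2S_\rho},\quad\cV=-\gamma(2\nabla'S\cdot\nabla'+\De S).
\end{equation}
At $\rho=0$ we prescribe $A_0=\chi v$ and $A_j=0$ for $j\ge1$. This determines the $A_j$ as formal power series in $\rho$. Their coefficients are differential expressions in $\chi v$ and $U$, supported in $\supp\chi$. Each term of a second component contains a factor $b$ or $\psi$, or a derivative of one of them, so it has the decay required in $Z^{k+2}$.

We truncate these series at order $M+2$, multiply them by a cut-off function of $\rho$, and set
\[
  W_\la=-e^{\la S}\sum_{j=0}^M\la^{-j}A_j .
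\]
Let $V_\la$ be a smooth extension of $\chi e^{i\la\theta}\nu$ with support in $O$, and let $\dot U_\la=W_\la+V_\la\cdot\nabla U$.

By \eqref{eq:conj}, $e^{-\la S}\cL W_\la$ consists of $-\la^{-M}\cL A_M$, of terms $\la^{1-j}O(\rho^M)$, and of terms that vanish to infinite order at $\rho=0$. We have $\rho^je^{-\la\rho/2}=O(\la^{-j})$, and each differentiation costs at most a factor $\la$. So the derivatives of $\cL W_\la$ up to order $k+1$ are $O(\la^{k+2-M})$, with the appropriate weights, and \eqref{eq:DF} gives \eqref{eq:res}. Formula \eqref{eq:Dv} gives \eqref{eq:exp} with
\[
  v_0=-\pa_\rho A_0-\beta v-\mathbf f(0),\qquad v_j=-\pa_\rho A_j\quad(j\ge1),
\]
evaluated at $\rho=0$ with $\chi=1$.

\step{2}{Computation of $v_0,v_1,v_2$.}
At $\rho=0$ we have $\gamma=-\frac12$ and $\cV=i\pa_\theta+E_0$, which gives \eqref{eq:v0}. From $\pa_\rho A_0=\cV A_0$ we obtain the identities of formal series
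\[
  \De A_0=\cE A_0,\qquad\cL A_0=\cN A_0,
\]
where
\[
  \cE=\cV^2+\cV_\rho+\beta\cV+\De',\qquad\cN=J\pa_t-\cE-\mathbf q .
\]
Here a subscript $\rho$ means that the coefficients are differentiated. Since $U=0$ on the boundary, at $\rho=0$ we have
\[
  \cE=\De_\perp+E_1,\qquad\mathbf q=f'(0)I,\qquad
  \mathbf q_\rho v=f''(0)\begin{pmatrix}a&0\\ b&a\end{pmatrix}v=f''(0)(a^2,2ab).
\]
Thus \eqref{eq:transport} gives $v_1=\frac12\cN v$, which is \eqref{eq:v1}. Differentiating \eqref{eq:transport} for $j=1$, we find at $\rho=0$
\[
  \pa_\rho^2A_1=-\tfrac12(\cV\cN+\cN\cV)v+\gamma_\rho\cN v+\tfrac12\cE_\rho v+\tfrac12\mathbf q_\rho v .
\]
Since $A_1=A_2=0$ at $\rho=0$, we have $v_2=\frac12\cL A_1=-\frac12(\pa_\rho^2A_1+\beta\pa_\rho A_1)$ there. Hence
\begin{equation}\label{eq:v2full}
  v_2=\tfrac14(\cV\cN+\cN\cV)v+\big(\tfrac14\beta-\tfrac12\gamma_\rho\big)\cN v-\tfrac14\cE_\rho v-\tfrac14\mathbf q_\rho v,
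\end{equation}
and this has the form \eqref{eq:v2}.

\step{3}{The case $n=2$.}
Here $\theta$ is arc length, so $\De_\perp=0$. Use a complex coordinate $z$ on $\R^2$ and compute modulo functions that vanish to infinite order at the boundary. We have $S_zS_{\bar z}=0$ and $\nabla S\ne0$. So locally, after interchanging $z$ and $\bar z$ if necessary, $S_z\ne0$ and $S_{\bar z}=0$. Then $T=4S_z\pa_{\bar z}$, and every formal solution of $TA=0$ satisfies $\cE A=\De A=0$. The boundary value of $A$ is arbitrary, so $\cE=0$ and $\cE_\rho=0$ at $\rho=0$. Therefore $\cN=J\pa_t-f'(0)$ in \eqref{eq:v2full}, and no second tangential derivatives occur.
\end{proof}

\section{Proof of Theorems \ref{thm:main} and \ref{thm:generic}}

We need a local version of the transversality theorem \cite[Theorem 5.4]{He05} in which the parameter ranges over an open set of the Fr\'echet space $Y^\infty$. Throughout, $\pi$ denotes the projection onto the variable $\phi$.

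\begin{lem}\label{lem:trans}
Let $X,Z$ be Banach spaces, $3\le m<\infty$, and let $F:X\times\cB^m\to Z$ be smooth. Let $z\in X\times\cB^\infty$ be a zero of $F$ at which $D_xF(z)$ is a Fredholm operator, with kernel of dimension $d$.
\begin{itemize}
\item[(i)] If $DF(z)$ maps $X\times Y^\infty$ onto $Z$, then $z$ has a neighbourhood $N$ in $X\times\cB^\infty$ such that $\pi\{z'\in N:F(z')=0,\ D_xF(z')\text{ is not onto}\}$ is nowhere dense in $\cB^\infty$.
\item[(ii)] Let $g:X\times\cB^m\to\R^{d+1}$ be smooth with $g(z)=0$. Suppose that each standard basis vector of $\R^{d+1}$ is the limit of a sequence $Dg(z)\zeta_\la$, where $\zeta_\la\in X\times Y^\infty$ and $DF(z)\zeta_\la\to0$. Then $z$ has a neighbourhood $N$ in $X\times\cB^\infty$ such that $\pi\big(N\cap F^{-1}(0)\cap g^{-1}(0)\big)$ is nowhere dense in $\cB^\infty$.
\end{itemize}
\end{lem}

\begin{proof}
(i) By a Lyapunov--Schmidt reduction near $z$ we may assume that $X$ and $Z$ have finite dimension. Choose a finite-dimensional subspace $Y_0\subset Y^\infty$ such that $DF(z)$ maps $X\times Y_0$ onto $Z$. This remains true on a neighbourhood $N=N_X\times N_Y$ with $N_X$ compact and $N_Y$ open. The set in question is then closed in $N_Y$. By Sard's theorem it meets each affine space $\phi+Y_0$ in a null set, so it has no interior point.

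(ii) Let $\Pi$ be a bounded projection of $Z$ onto the range $R$ of $D_xF(z)$. The operator $D_xF(z):X\to R$ has a bounded right inverse. Changing the $X$-component of $\zeta_\la$ by $o(1)$, we may therefore assume that $\Pi DF(z)\zeta_\la=0$. It follows that the derivative of $(\Pi F,g)$ at $z$ maps $X\times Y^\infty$ onto $R\times\R^{d+1}$. The partial derivative of $(\Pi F,g)$ with respect to $x$ has index $-1$ near $z$, so it is never onto there. Now apply (i) to $(\Pi F,g)$.
\end{proof}

We apply the lemma to sets of smooth solutions which, after multiplication by their weights, converge with all derivatives as $t\to\pm\infty$. We give these sets the topology of weighted uniform convergence of all derivatives, together with the topology of $\cB^\infty$. They are then separable and metrizable. Such a set thus has meagre projection as soon as each of its points has a neighbourhood with meagre projection.

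\begin{proof}[Proof of Theorem~\ref{thm:main}]
The alternative hypotheses on $f$ are needed only in Steps 6 and 7.

\step{1}{Reduction to $m=\infty$.}
For $j\ge1$ let $\cK_j$ be the set of all $(f,\phi)\in\cC^2(\R)\times\cB^3$ for which \eqref{eq:main} and \eqref{eq:adj} have solutions $u,\psi$ on $\Om_\phi\times\R$ with
\[
  |u|\le j,\qquad|u_t|\le je^{-|t|/j},\qquad|\psi|\le j,\qquad\max|\psi(\cdot,0)|\ge1 .
\]
The Morse--Smale property fails exactly on $\bigcup_j\cK_j$. Indeed, a non-hyperbolic equilibrium and an element of the kernel of its linearization give a stationary pair $(u,\psi)$ of this kind. A non-transversal connecting orbit gives such a pair by (F1), after a shift in time. Conversely, for any such pair $u$ converges to equilibria $e_\pm$. If these are hyperbolic, then the existence of $\psi$ shows that $u$ is not stationary, and by (F1) the intersection along $u$ is not transversal.

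Each $\cK_j$ is closed with respect to convergence of $f$ in $\cC^2_{loc}$ and of $\phi$ in $\cC^3$. This is because along a convergent sequence the pulled back solutions are bounded in $\cH^2_0$, by $L^p$ and Schauder estimates, so that a subsequence converges locally in $\cC^{2,1}$.

Hence $\cM^m(f)$ is a $G_\delta$ for $3\le m\le\infty$. Since $\cB^\infty$ is a Baire space and is dense in $\cB^m$, it remains to show that $\cB^\infty\setminus\cM^\infty(f)$ is meagre.

\step{2}{The $\phi\in\cB^\infty$ with a non-hyperbolic equilibrium form a meagre set.}
This is essentially known \cite{ST,He05}. We give the proof for our class of deformations. Consider $\cG$ on time-independent functions of class $\cC^{2+\alpha}$, where its linearization is Fredholm of index $0$. Proposition~\ref{prop:had} holds with the variable $t$ omitted. We divide the pairs $(e,\phi)$, with $e$ a non-hyperbolic equilibrium on $\Om_\phi$, into three classes according to $a=\pa_\nu e$ and $f(0)$.

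Suppose that $a\not\equiv0$ on $\Ga$. If $\psi\in\ker(\De+f'(e))$ annihilates the range of $D\cG$, then $a\,\pa_\nu\psi=0$ on $\Ga$ by \eqref{eq:had}, and $\psi=0$ by (F4). So Lemma~\ref{lem:trans}(i) applies.

Suppose that $a\equiv0$ on $\Ga$ and $f(0)\ne0$. For any $\si\in\cC_c^\infty(\Ga)$ we may take $W=0$ in Proposition~\ref{prop:had}. This gives an element of $\ker D\cG$ along which $a$ has derivative $-\si f(0)$. So Lemma~\ref{lem:trans}(ii) applies, with $g$ given by the values of $a$ at $d+1$ points of $\Ga$.

Suppose that $a\equiv0$ on $\Ga$ and $f(0)=0$. Then $e=0$ by (F4), and $f'(0)$ is the $j$-th Dirichlet eigenvalue of $-\De$ on $\Om_\phi$ for some $j$. This eigenvalue is continuous in $\phi$ and increases strictly when a piece of $\Ga$ is pushed inwards. So for each $j$ these $\phi$ form a nowhere dense set.

\step{3}{Reduction to the obstruction \eqref{eq:obstruction}.}
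Let $u$ be a non-transversal connecting orbit on $\Om_\phi$, $\phi\in\cB^\infty$. By (F1) and (F2), $D_u\cG(u,\phi)$ is Fredholm and not onto. By Lemma~\ref{lem:trans}(i), those pairs $(u,\phi)$ for which $D\cG(u,\phi):\cD^0_0\times Y^\infty\to\cH^0_0$ is onto have meagre projection. For each of the remaining pairs, (F2) provides a bounded solution $\psi\ne0$ of \eqref{eq:adj} that annihilates the range of $D\cG$. Then \eqref{eq:had} gives
\begin{equation}\label{eq:M0}
  \int_\R a(x,t)\,b(x,t)\,dt=0\qquad\text{for all }x\in\Ga .
\end{equation}
By Lemma~\ref{lem:asy} there is an $\eps\in\{1,\frac12,\frac13,\dots\}$ such that $\psi$ and all its derivatives are $O(e^{-2\eps|t|})$, and such that $\De+f'(e_\pm)$ have no eigenvalue in $[-\eps,\eps]$.

Fix $\eps$, and let $\cZ$ be the set of all triples $z=(u,\psi,\phi)$ with these properties, including \eqref{eq:M0}. It suffices to show that $\pi(\cZ)$ is meagre.

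For every $k$ we have $\cZ\subset\cF^{-1}(0)\subset X^k\times\cB^{k+3}$. At points of $\cZ$ the operator $D_U\cF=\cL$ is Fredholm. Indeed, it is triangular, and (F2) applies to both diagonal entries. For the second entry one reverses time and conjugates by $\cosh(\eps t)$, which shifts the limiting potentials by $\pm\eps$.

Suppose, for a contradiction, that $\pi(\cZ)$ is not meagre. Remove from $\cZ$ all relatively open subsets with meagre projection, and call the remainder $\cZ^*$. By the Lindel\"of property the removed set has meagre projection. Hence $\cZ^*\ne\emptyset$, and
\begin{equation}\label{eq:fat}
  \pi(N\cap\cZ^*)\text{ is not meagre if $N$ is a neighbourhood of a point of }\cZ^* .
\end{equation}

\step{4}{Identities on $\cZ^*$ can be differentiated and expanded.}
Let $G$ be a smooth map from $X^k\times\cB^{k+3}$ to the continuous real functions, or tensor fields, on $\pa\Om$. Assume that $G(z')=0$ on $\Ga$ for every $z'\in\cZ^*$. Fix $z\in\cZ^*$, and let $\dot G$ be the derivative of $G$ at $z$ along the variations of Proposition~\ref{prop:osc}. Assume that $\dot G$ vanishes outside $\supp\chi$, and that in the interior of $\{\chi=1\}$ it is a finite sum
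\[
  \dot G=e^{i\la\theta}\sum_s\la^sG_s,
\]
with $G_s$ continuous on $\Ga'$ and independent of $\chi$. We claim that
\begin{equation}\label{eq:principle}
  G_s=0\ \text{ on }\Ga'\qquad\text{for all }s\ge-2 .
\end{equation}

Otherwise let $s\ge-2$ be the largest index with $G_s\not\equiv0$. In the tensor case, pass to a component in a chart. Let $d=\dim\ker D_U\cF(z)$. Choose distinct points $x_0,\dots,x_d$ at which $G_s\ne0$, and cut-off functions $\chi_j$ with disjoint supports such that $\chi_j=1$ near $x_j$. Put $g=(G(x_0),\dots,G(x_d))$ and
\[
  \zeta^j_\la=\operatorname{Re}\frac{(\dot U_\la,V_\la)}{e^{i\la\theta(x_j)}\la^sG_s(x_j)},
\]
where the variation is formed with $\chi=\chi_j$. Then $Dg(z)\zeta_\la^j$ tends to the $j$-th basis vector, and $D\cF(z)\zeta^j_\la=O(\la^{-1})$ by \eqref{eq:res}. Since $\cF$ and $g$ vanish on $\cZ^*$, Lemma~\ref{lem:trans}(ii) contradicts \eqref{eq:fat}.

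\step{5}{Each identity produces new ones.}
For a polynomial $\Phi\in\R[a_0,a_1,a_2,\dots]$ and a pair $v=(a,b)$ of functions of $t$, put
\[
  P_\Phi(v)=\int_\R\Phi(a,a_t,a_{tt},\dots)\,b\,dt .
\]
Let $\cI$ be the linear span of all homogeneous $\Phi$ of positive degree such that
\begin{equation}\label{eq:I}
  P_\Phi(v(x,\cdot))=0\qquad\text{for all }z\in\cZ^*\text{ and }x\in\Ga .
\end{equation}
By \eqref{eq:M0} we have $a_0\in\cI$. Let $\mathsf D$ and $\mathsf R$ be the derivations of the polynomial ring given by $\mathsf Da_j=a_{j+1}$ and $\mathsf Ra_j=\mathsf D^j(a_0^2)$. They commute. We claim that
\begin{equation}\label{eq:closed}
  \mathsf D\,\cI\subset\cI,\qquad f''(0)(\mathsf R+2a_0)\,\cI\subset\cI .
\end{equation}

Let $\Phi$ be homogeneous of degree $p-1\ge1$ and satisfy \eqref{eq:I}. Then $P=P_\Phi$ is homogeneous of degree $p$. We write $P'$ and $P''$ for its derivatives at $v(x,\cdot)$. An integration by parts gives the first of the identities
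\begin{equation}\label{eq:Pprime}
  P'[Jv_t]=2P_{\mathsf D\Phi}(v),\qquad P'[(a^2,2ab)]=P_{(\mathsf R+2a_0)\Phi}(v),
\end{equation}
and the second is the definition of $\mathsf R$. Define a symmetric tensor field on $\pa\Om$ by
\[
  B_{jl}=P''[\pa_jv,\pa_lv],
\]
where $\pa_j$ are tangential coordinate derivatives. For $z\in\cZ^*$, Euler's identity and differentiation of \eqref{eq:I} along $\Ga$ give $P'[v]=0$, $P'[\pa_jv]=0$ and $P'[\pa_j\pa_lv]=-B_{jl}$. Consequently
\begin{equation}\label{eq:kill}
  P'[E_1v]=0,\qquad P'[\De_\perp v]=B(\nabla\theta,\nabla\theta)-\tr B .
\end{equation}

For $k$ large, Step 4 applies to $G=P(v)$, for which $\dot G=P'[\dot v]$. It yields
\begin{equation}\label{eq:v1v2}
  P'[v_1]=0,\qquad P'[v_2]=0 .
\end{equation}
By \eqref{eq:v1}, \eqref{eq:Pprime} and \eqref{eq:kill}, the first equation says that for all $z\in\cZ^*$ and all unit tangent vectors $\xi$ at points of $\Ga$
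\begin{equation}\label{eq:order1}
  2P_{\mathsf D\Phi}(v)+\tr B-B(\xi,\xi)=0 .
\end{equation}
If $n=2$, the last two terms cancel.

If $n\ge3$, we show that $B=0$ on $\Ga$ by a second application of Step 4. Let $\mathfrak g$ be the metric of $\pa\Om_\phi$, pulled back to $\pa\Om$. By \eqref{eq:order1} we have $B=\kappa\mathfrak g$ on $\Ga$ for a real function $\kappa$. Thus the trace-free part
\[
  G=B^\circ=B-\frac{\tr B}{n-1}\,\mathfrak g
\]
vanishes on $\Ga$ for all $z\in\cZ^*$. This map $G$ satisfies the assumptions of Step 4 for large $k$. To compute $G_1$, use \eqref{eq:exp} and \eqref{eq:v0} to write
\[
  \dot v=\eta v+\tilde v,\qquad\eta=e^{i\la\theta}(\la+c),\qquad
  \tilde v=e^{i\la\theta}\big(-i\pa_\theta v-\mathbf f(0)+O(\la^{-1})\big),
\]
where $c$ is a scalar function on $\Ga'$. The contribution of $\eta v$ to $\dot B_{jl}$ is
\[
  p\,\eta B_{jl}+\pa_j\eta\,P''[v,\pa_lv]+\pa_l\eta\,P''[v,\pa_jv]=p\,\eta B_{jl},
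\]
because $P''[v,\pa_jv]=(p-1)P'[\pa_jv]=0$. Its trace-free part is zero. Next,
\[
  \tilde v=O(1),\qquad\pa_j\tilde v=\la e^{i\la\theta}\,\pa_j\theta\,\big(\pa_\theta v-i\,\mathbf f(0)\big)+O(1),
\]
and $P''[\pa_\theta v,\pa_lv]=\kappa\,\pa_l\theta$, while $P''[\mathbf f(0),\pa_lv]$ is real. Finally, $V_\la$ is normal on the boundary, so $\dot{\mathfrak g}$ is a constant multiple of $e^{i\la\theta}$ times the second fundamental form. It contributes only to $G_0$. Altogether
\[
  \operatorname{Re}G_1=2\kappa\,(d\theta\otimes d\theta)^\circ .
\]
Since $n-1\ge2$, the tensor $(d\theta\otimes d\theta)^\circ$ is not zero. So \eqref{eq:principle} gives $\kappa=0$. Hence $B=0$ on $\Ga$, and therefore also $P'[E_2v]=0$.

In every dimension, \eqref{eq:order1} now gives $\mathsf D\Phi\in\cI$, that is, $P'[Jv_t]=0$. It follows that $P'$ annihilates the last two terms of \eqref{eq:v2}; for $n=2$ we use here the last assertion of Proposition~\ref{prop:osc}. The second term of \eqref{eq:v2} is purely imaginary. The real part of the second equation in \eqref{eq:v1v2} therefore reads
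\[
  f''(0)\,P'[(a^2,2ab)]=0 .
\]
In view of \eqref{eq:Pprime}, this proves \eqref{eq:closed}.

\step{6}{The contradiction for analytic $f$.}
For this step and the next, fix $z=(u,\psi,\phi)\in\cZ^*$. Lemma~\ref{lem:asy} attaches two eigenfunctions to $u_t$ and two to $\psi$. By (F4), the normal derivative of each of them is non-zero on an open dense subset of the boundary. Fix $x\in\Ga$ at which all four are non-zero, and write $a(t)=a(x,t)$, $b(t)=b(x,t)$. By Lemma~\ref{lem:asy} the functions $a'$ and $b$ decay exponentially, and there is a $t_0>0$ such that
\begin{equation}\label{eq:signs}
  a'a''<0\ \text{ and }\ b\ne0\ \text{ on }[t_0,\infty),\qquad a'a''>0\ \text{ on }(-\infty,-t_0].
\end{equation}

Suppose that $f$ is analytic. By (F3) the function
\[
  C(\tau)=\int_\R a(t+\tau)\,b(t)\,dt
\]
is real analytic on $\R$. By \eqref{eq:closed} we have $a_j\in\cI$ for all $j$, so all derivatives of $C$ vanish at $0$. Hence $C\equiv0$. Taking the Fourier transform of $C'$, we obtain
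\[
  \widehat{a'}(\omega)\,\widehat b(-\omega)=0\qquad\text{for all }\omega\in\R .
\]
Both factors are real analytic, because $a'$ and $b$ decay exponentially. So $a'\equiv0$ or $b\equiv0$, contrary to \eqref{eq:signs}.

\step{7}{The contradiction for $f''(0)\ne0$.}
By \eqref{eq:closed}, $\cI$ is invariant under $\mathsf D$ and $\mathsf R+2a_0$. It is therefore invariant under multiplication by $a_1$ and by $a_2$, since
\[
  [\mathsf D,\mathsf R+2a_0]=2a_1,\qquad[\mathsf D,a_1]=a_2 .
\]
Moreover $a_0\in\cI$ and $(\mathsf R+2a_0)a_0^j=(j+2)a_0^{j+1}$, so $\cI$ contains all positive powers of $a_0$. Applying $\mathsf D$, we get $a_0^ja_1\in\cI$ for all $j\ge0$. Thus $a_1\R[a_0,a_1,a_2]\subset\cI$.

Let $\Theta=(a,a',a''):\R\to\R^3$. The image under $\Theta$ of the finite signed measure $a'b\,dt$ has compact support, and we have just shown that it annihilates all polynomials. So it is zero. Consequently
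\begin{equation}\label{eq:local}
  \int_Ia'b\,dt=0\qquad\text{for every compact interval $I$ with }\Theta^{-1}(\Theta(I))=I .
\end{equation}
By \eqref{eq:signs}, $a'b$ has no zero in $(t_0,\infty)$. It remains to find there an interval of positive length to which \eqref{eq:local} applies. (Injectivity properties of a similar kind, at interior points, are used in \cite{BJR}.)

By \eqref{eq:signs}, $a$ is strictly monotone on $(t_0,\infty)$, with a smooth inverse $h$, and $\Theta((t_0,\infty))$ does not meet $\Theta((-\infty,-t_0])$. So we only have to avoid the relatively closed set
\[
  H=\{t>t_0:\Theta(t)\in\Theta([-t_0,t_0])\} .
\]
Let $H'$ be the set of all $s\in[-t_0,t_0]$ with $\Theta(s)\in\Theta((t_0,\infty))$. The function $\tau=h\circ a$ is smooth near $H'$ and maps $H'$ onto $H$. For $s\in H'$ we have $\Theta(\tau(s))=\Theta(s)$, and therefore
\[
  \tau'(s)=\frac{a'(s)}{a'(\tau(s))}=1 .
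\]
Hence the Lebesgue measure of $H$ is at most $\int_{H'}|\tau'|\,ds\le2t_0$. The open set $(t_0,\infty)\setminus H$ is thus non-empty, and any compact interval of positive length in it contradicts \eqref{eq:local}.

Under either hypothesis on $f$ we have reached a contradiction. So $\pi(\cZ)$ is meagre, and Steps 1--3 give the theorem.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:generic}]
Let $(N_l)$ be a countable base of non-empty open subsets of $\cB^m$, and let $\cK_j$ be the closed sets of Step 1. The set
\[
  \mathcal O_{jl}=\{f\in\cC^r(\R):(f,\phi)\notin\cK_j\text{ for some }\phi\in N_l\}
\]
is open in both topologies. By Theorem~\ref{thm:main} it contains all real analytic functions, so it is dense by Whitney's approximation theorem \cite{Wh}. If $f\in\bigcap_{j,l}\mathcal O_{jl}$, then each of the closed sets $\{\phi\in\cB^m:(f,\phi)\in\cK_j\}$ is nowhere dense. The complement of their union is $\cM^m(f)$.
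\end{proof}

\end{document}
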